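\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{rmk}[equation]{Remark}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\e}{\mathbf{e}}

\title{A splitting theorem for Chow motives under flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bondal, Orlov and Kawamata conjectured that a flip $X\dashrightarrow Y$ of smooth projective varieties embeds the derived category of $Y$ in that of $X$. This would make the rational Chow motive of $Y$, up to Tate twists, a direct summand of the motive of $X$. We prove this statement about motives for all flips, with integral coefficients and over any perfect field. A similar result holds whenever $Y$ is the ample model of $K_X+H$ with $H$ ample. The proof compares two completions of a deformed cycle complex on the loop space of a common affine open subset, and does not use resolution of singularities. We deduce inequalities between the Hodge numbers of $X$ and $Y$ in every characteristic.
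\end{abstract}

\maketitle

\section{Introduction}

A basic fact about Chow motives is the blowup formula
\[
h(X)\cong h(Y)\oplus h(C)(-1)\oplus\dots\oplus h(C)(1-c),
\]
where $X$ is the blowup of a smooth projective variety $Y$ along a smooth centre $C$ of codimension $c$. Thus blowing down removes a direct summand from the motive. The minimal model program needs a second operation, and one can ask whether it has the same effect. Recall that a \emph{flip} is a birational map $X\dashrightarrow Y$ given by small contractions
\[
X\longrightarrow Z\longleftarrow Y
\]
such that $-K_X$ and $K_Y$ are ample over $Z$. Even when $X$ and $Y$ are smooth, no classification of the exceptional loci is known. Motivic integration expresses the difference of the classes of $X$ and $Y$ as a sum with terms of both signs, so it does not answer the question.

A positive answer is predicted by derived categories. Bondal and Orlov \cite{BO} and Kawamata \cite{Kawamata} conjectured that a flip of smooth projective varieties induces a fully faithful functor $D^b(Y)\to D^b(X)$. By Orlov \cite[Proposition 1]{Orlov}, such a functor makes the rational motive of $Y$ a summand of that of $X$, up to Tate twists. We prove this consequence of the conjecture unconditionally and with integral coefficients. It follows for example that torsion-free cohomology, the integral Hodge conjecture and finite-dimensionality of the motive all pass from $X$ to $Y$.

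\subsection{Main result}
Let $k$ be a perfect field. We write $\Delta_Y$ for the class of the diagonal and $\circ$ for composition of correspondences.

\begin{thm}\label{thm:flip}
Let $f:X\dashrightarrow Y$ be a birational map of smooth projective $n$-dimensional varieties over $k$, compatible with morphisms to a projective variety $Z$. Suppose that $-K_X$ and $K_Y$ are ample over $Z$. Then there are classes
\[
\Phi_i\in \CH^{n-i}(X\times Y),\qquad \Psi_i\in \CH^{n+i}(Y\times X)\qquad(0\le i\le n),
\]
with $\Phi_0$ and $\Psi_0$ the closures of the graphs of $f$ and $f^{-1}$, such that
\[
(\Phi_0+\dots+\Phi_n)\circ(\Psi_0+\dots+\Psi_n)=\Delta_Y .
\]
\end{thm}

If we allow a formal parameter, the method also applies to a minimal model program with scaling \cite{BCHM} whose intermediate models may be singular.

\begin{thm}\label{thm:scaling}
Let $f:X\dashrightarrow Y$ be a birational contraction of smooth projective varieties over $k$. Suppose that $f$ is the ample model of $G=K_X+H$ for an ample $\mathbb Q$-divisor $H$, that is, $f_*G$ is ample and $G-f^*f_*G$ is effective. Then there are
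\[
\Phi\in \CH(X\times Y)[q],\qquad \Psi\in \CH(Y\times X)((q))
\]
such that $\Phi\circ\Psi=\Delta_Y$.
\end{thm}

In particular, this applies to every smooth projective birational model $X$ of a smooth projective variety $Y$ with ample canonical bundle.

\begin{rmk}
To our knowledge, the motive of $Y$ was previously known to split off only for flips with an explicit local model. Standard flips were treated by Lee, Lin and Wang \cite{LLW} and by Jiang \cite{Jiang1}; see \cite{Jiang2} for flips of Grassmannian type. In characteristic zero, decompositions of quantum cohomology are known for blowups \cite{Iritani} and for certain variations of GIT quotients \cite{GYY}. Our theorems make no assumption on the exceptional loci. Kawamata stated his conjecture for all $K$-inequalities, and counterexamples in that generality were recently given in \cite{ZZ}.

We do not construct a functor between the derived categories, and we do not know whether the Tate twists can be removed in general, as they can for standard flips. The method does not settle Wang's conjecture \cite{Wang} that $K$-equivalent varieties have isomorphic motives.
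\end{rmk}

\subsection{Outline of the argument}
Choose an affine open subset $U$ common to $X$ and $Y$. A formal loop in $U$ extends uniquely to an arc in $X$ and to an arc in $Y$. The loop space of $U$ and the two arc spaces therefore have the same cycles of finite codimension, but three different notions of rational equivalence.

We deform the differential of Rost's cycle complex on the loop space by allowing the loop to have extra poles, at which it meets the boundary of $X$ transversally, and letting these poles collide with the origin. The deformed complex has two filtrations, whose graded pieces are the cycle complexes of the two arc spaces. The class of the diagonal forces the spectral sequences to degenerate, so the two completions compute the Chow groups of $X$ and of $Y$ with Laurent series coefficients. Our hypothesis on the canonical class implies that the first completion is contained in the second. This inclusion gives the splitting.

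The construction is an algebraic counterpart of Floer theory. The idea of comparing birational varieties through two Novikov completions of a complex attached to a common affine open subset is due to McLean \cite{McLean}, who used symplectic cohomology to study Calabi--Yau manifolds. Deformations of symplectic cohomology by boundary divisors are studied in \cite{BSV}. For algebraic loop spaces as models of Floer theory see \cite{AK, Budur}. Our use of Newton's method and Weierstrass preparation follows Drinfeld \cite{Drinfeld1, Drinfeld2}, and loops with moving poles come from \cite{BD}.

Section \ref{s:loops} sets up cycles on loop spaces, and Section \ref{s:deform} constructs the deformation. In Section \ref{s:energy} we compare it with the arc spaces, and in Section \ref{s:complete} we compute the two completions. The theorems are proved in Section \ref{s:main}, and Section \ref{s:app} contains applications.

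\subsection{Conventions}
Varieties are integral, and $\CH$ is the total Chow group with integral coefficients. A birational contraction is a birational map whose inverse contracts no divisor. The letter $T$ denotes a separated scheme of finite type over $k$.

In Sections \ref{s:loops}--\ref{s:complete} we fix a birational contraction $f:X\dashrightarrow Y$ of smooth projective varieties of dimension $n\geq1$, and $V$ stands for either $X$ or $Y$. We fix a common affine open subset $U$. We take it so small that it is cut out in $\A^n\times\A^{n'}$ by $n'$ equations $P(u,z)=0$, with $\partial P/\partial z$ invertible on $U$. Let $D_V$ be the reduced divisor $V\setminus U$. A \emph{boundary divisor} on $V$ is a divisor supported on $D_V$. An example is the divisor $K_V$ of $du_1\wedge\dots\wedge du_n$.

\section{Cycles on loop spaces}\label{s:loops}

For a scheme $S$ of finite type over $k$, Rost's complex \cite{Rost} is
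\[
C_r(S)=\bigoplus_{x\in S}K^M_r(\kappa(x)),\qquad \partial:C_r(S)\to C_{r-1}(S).
\]
The component of $\partial$ from $y$ to $x$ vanishes unless $x$ has codimension one in $\bar y$. In that case it is the sum, over the discrete valuation rings of the normalisation of $\mathcal O_{\bar y,x}$, of the residue followed by the norm to $\kappa(x)$. We write $A_p(S,r)$ for the part of the homology in degree $r$ supported on points of dimension $p$. Thus $A_p(S,0)=\CH_p(S)$.

These complexes have proper pushforwards, smooth pullbacks, multiplication by units, and cross products satisfying the Leibniz rule. Pullback to an affine space bundle is a quasi-isomorphism \cite[\S\S4, 8, 14]{Rost}.

\begin{defn}
We call a scheme $S$ \emph{placid} if it is the limit of a tower of affine space bundles $S_{M+1}\to S_M$ between schemes of finite type. A point of $S$ is \emph{stable} if it is a maximal point of a constructible subset, or equivalently the generic point of a fibre of $S\to S_M$ for $M\gg0$. We put $C(S)=\operatorname{colim}_M C(S_M)$.
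\end{defn}

The local ring at a stable point is obtained from a local ring of some $S_M$ by adjoining variables and localising. It is noetherian, and its one-dimensional integral quotients have finite normalisation. The group $C_r(S)$ is the sum of $K^M_r(\kappa(x))$ over the stable points, and $\partial$ is given by the same rule as before. So $C(S)$ does not depend on the tower. Products and finitely presented subschemes of placid schemes are placid. For an increasing union of placid schemes along finitely presented closed immersions, we take the union of the complexes.

Let $JV=\lim J_MV$ be the arc space, where $J_MV$ parametrises maps from $\Spec k[t]/t^M$ to $V$. Then $JV\times T$ is placid, and $C(V\times T)\to C(JV\times T)$ is a quasi-isomorphism. For a stable point $x$ with image $x_M$ in $J_MV\times T$ we put
\[
d_V(x)=\dim\overline{x_M}-nM\qquad(M\gg0).
\]
Note that $d_V(x)\le\dim T$.

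\begin{lem}\label{lem:contact}
The order of contact with $D_V$ is finite at every stable point of $JV\times T$. It is bounded on any set of stable points on which $d_V$ is bounded below.
\end{lem}
\begin{proof}
Every jet lifts to an arc that is not contained in $D_V$, which gives the first claim. The arcs with contact at least $j$ form a decreasing sequence of closed constructible subsets of $JV$. If their codimensions were bounded, then some irreducible component of one of them would lie in all of them. Its generic point would be stable and have infinite contact.
\end{proof}

For a monic polynomial $\pi\in R[t]$, let $\hat R_\pi$ be the $\pi$-adic completion of $R[t]$. An element of $\hat R_\pi[1/\pi]$ has a unique expansion $\sum_{j\ge -N} a_j(t)\pi^j$ with $\deg a_j<\deg\pi$.

\begin{defn}
Let $\cB_\ell$ be the functor of pairs $(\pi,\gamma)$, where $\pi$ is monic of degree $\ell$ and $\gamma\in U(\hat R_\pi[1/\pi])$. Let $\cB_\ell^N$ be the subfunctor on which $\pi^Nu(\gamma)$ and $\pi^Nz(\gamma)$ have entries in $\hat R_\pi$. The \emph{loop space} $\cL$ is the fibre of $\cB_1$ over $\pi=t$, and $\cL^N=\cL\cap\cB_1^N$.
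\end{defn}

\begin{lem}\label{lem:placid}
For $M\gg0$ we have $\cB^N_\ell\cong S_M\times\A^\infty$, where $S_M$ is of finite type and $\A^\infty$ records the coefficients of $\pi^j$ in $u(\gamma)$ for $j\ge M$. The map $(\pi,\,u \bmod \pi^M)$ on $S_M$ is quasi-finite.
\end{lem}
\begin{proof}
Choose a polynomial matrix $I$ and an expression for $I\cdot\partial P/\partial z-1$ as a combination of the equations $P$. Consider the coefficients in this expression, and the Taylor coefficients of $I$ and $P$. Choose $c\ge N$ such that all of these have poles of order at most $c$ on tuples with poles of order at most $N$. Put $M_0=2c+1$.

Let $(u,z_0)$ have poles of order at most $N$. We claim that $P(u,z)=0$ has a solution $z\equiv z_0 \bmod \pi^{M_0}$ if and only if
\begin{equation}\label{eq:newton}
P(u,z_0)\equiv0 \bmod \pi^{M_0-c},\qquad I(u,z_0)P(u,z_0)\equiv 0 \bmod \pi^{M_0},
\end{equation}
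and that this solution is unique. The first congruence implies that $I\cdot\partial P/\partial z\equiv1\bmod\pi$ at $(u,z_0)$. Necessity then follows from Taylor's formula. Conversely, if \eqref{eq:newton} holds, then $I(u,z_0)$ is invertible over $\hat R_\pi[1/\pi]$, and
\[
h\longmapsto h-I(u,z_0)P(u,z_0+h)
\]
is a $\pi$-adic contraction of $\pi^{M_0}\hat R_\pi^{n'}$. This proves the claim.

Now take for $z_0$ the truncation of $z$ modulo $\pi^{M_0}$. The conditions \eqref{eq:newton} involve only $u$ modulo $\pi^{M_0+2c}$, which gives the product decomposition. Quasi-finiteness holds because $u:U\to\A^n$ is \'etale and, for $R$ a field, $\hat R_\pi[1/\pi]$ is a finite product of fields.
\end{proof}

The inclusion $\cB_\ell^N\subset\cB_\ell^{N+1}$ is given by finitely many equations, so $C(\cB_\ell\times T)$ is defined. For a stable point $x$ let
\[
d(x)=\dim\overline{x_M}-nM\ell\qquad(M\gg0),
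\]
where $x_M$ is the image in $S_M\times T$. By the lemma, $\dim\overline{x_M}$ is the transcendence degree of the field generated by $\pi$, by $u\bmod\pi^M$, and by the image of $x$ in $T$. Hence $d$ does not depend on any choices. If a stable point $x$ has codimension $c$ in $\bar y$, then $d(x)=d(y)-c$.

We will use two identifications. If $\pi'$ and $\pi''$ generate the unit ideal, then a loop around $\pi'\pi''$ is a pair consisting of a loop around $\pi'$ and a loop around $\pi''$. For $m\ge1$, a loop around $t^m\pi$ is the same as a loop around $t\pi$. Both identifications respect the pole bounds up to a constant factor, so they respect the cycle complexes. The function $d$ is additive under the first, and the second identifies $\cL$ with the fibre over $t^m$ without changing $d$.

A loop over a field extends uniquely to an arc $\gamma$ in $V$. For a point $x$ of $\cL\times T$ and a boundary divisor $B$ on $V$, we put $v_x(B)=\ord_t\gamma^*B$. If $g_0,\dots,g_l\in H^0(V,B)\subset\mathcal O(U)$ generate $\mathcal O(B)$, then
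\begin{equation}\label{eq:poles}
v_x(B)=-\min_\nu \ord_t g_\nu(\gamma).
\end{equation}

\begin{lem}\label{lem:stable}
Extending loops to arcs identifies the stable points of $\cL\times T$ with those of $JV\times T$, preserving residue fields. Moreover
\[
d_V(x)=d(x)+v_x(K_V).
\]
\end{lem}
\begin{proof}
Let $J^j\subset JV$ be the subscheme where $\gamma^*D_V=\dv(t^j)$. The map $\coprod_j J^j\to\cL$ is bijective on points over any field, and by Lemma \ref{lem:contact} all stable points of $JV$ lie in the source.

On the graph of $(1:u:z):V\dashrightarrow\mathbb P^{n+n'}$, the pullbacks of $D_V$ and of the hyperplane at infinity have the same support. So $j$ and the pole order of $(u,z)$ bound each other. The preimage of $\cL^N\times T$ is therefore constructible. It maps to $\cL^N\times T$ by a continuous bijection for the constructible topologies, which are compact Hausdorff. Thus constructible sets correspond.

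A maximal point of a constructible set in $\cL^N\times T$ remains maximal in its preimage in $J^j\times T$. Conversely, a stable point $x$ of $JV\times T$ lies in a constructible set $W\subset \bar x\cap (J^j\times T)$. By continuity, the image of $W$ consists of specialisations of $x$. This proves the first statement.

The second is the usual change of variables computation, as in \cite[Lemma 3.4]{DL}. Take $M'\gg M\gg0$. The set $W$ is a union of fibres of $\cL^N\times T\to S_M\times T$, and on $W$ this map factors through $J_{M'}V\times T$. The two images of $W$ have dimensions $d(x)+nM$ and $d_V(x)+nM'$.

Let $\gamma$ be the arc at a geometric point over $x$, defined over a field $F$. The fibre over its image in $S_M\times T$ is the image of the ball $u(\gamma)+t^MF[[t]]^n$ under the local inverse of $u$. Let $\zeta$ be \'etale coordinates on $V$ at $\gamma(0)$. By the inverse function theorem over $F((t))$, they map this fibre onto
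\[
\zeta(\gamma)+\frac{\partial\zeta}{\partial u}(\gamma)\,t^MF[[t]]^n .
\]
The determinant of this matrix has order $-v_x(K_V)$. So the image of the fibre in $J_{M'}V$ has dimension $nM'-nM+v_x(K_V)$, and the formula follows.
\end{proof}

\section{Deforming the differential}\label{s:deform}

Let $D_a$ be the prime components of $D_X$. The components of $D_Y$ are the transforms of those $D_a$ that are not $f$-exceptional. Since $k$ is perfect, each $D_a$ is generically smooth. Let $\eta_a\in\cL$ be the generic arc of $X$ with $\gamma(0)\in D_a$. It is transversal to $D_a$, and if $D_a$ is not exceptional we get the same loop from $Y$.

For a boundary divisor $B$ on $X$ or $Y$ we put $v_a(B)=v_{\eta_a}(B)$. This is the coefficient of $D_a$ in $B$ or in $f^*B$, respectively. For a tuple $\e=(e_a)$ of non-negative integers we write
\[
|\e|=\sum e_a,\qquad \langle\e,B\rangle=\sum e_av_a(B).
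\]

Let $\cB_m^*\subset\cB_m$ be the open part of pairs $(Q,\gamma)$ with $Q(0)\ne0$. Let $\mathrm{Conf}_m$ be the space of $m$ distinct nonzero ordered points $s_i$ of $\A^1$. The map $Q=\prod(t-s_i)$ makes it a Galois cover of the space of squarefree $Q$ with $Q(0)\neq0$. The pullback of $\cB_m^*$ to this cover is $\mathrm{Conf}_m\times\cL^m$.

\begin{defn}
For $|\e|=m$, let $\theta_\e\in C_0(\cB^*_m)$ be the cycle whose pullback to $\mathrm{Conf}_m\times\cL^m$ is
\[
\sum\,[\mathrm{Conf}_m]\times\eta_{a_1}\times\dots\times\eta_{a_m},
\]
where the sum runs over the sequences in which each $a$ occurs $e_a$ times.
\end{defn}

This cycle has all multiplicities equal to one. Lemma \ref{lem:stable} gives $d(\eta_a)=-1-v_a(K_X)$, so all points of $\theta_\e$ satisfy $d=-\langle\e,K_X\rangle$.

Let $\cL_m$ be the space of monic polynomials $Q$ of degree $m$ together with a loop around $tQ$. For $m'+m''=m$, the closed subspace where $t^{m'}$ divides $Q$ is $\cL_{m''}$. The stratum where $Q$ vanishes to order exactly $m'$ at the origin is $\cL\times\cB^*_{m''}$. In particular, the open stratum is $\cL\times\cB^*_m$ and the closed stratum $Q=t^m$ is $\cL$.

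\begin{defn}
Let $\alpha\in C_r(\cL\times T)$ and $|\e|=m$. Regard $\alpha\times\theta_\e$ as an element of $C_r(\cL_m\times T)$ supported at points of the open stratum. We define
\[
\partial_\e\alpha\in C_{r-1}(\cL\times T)
\]
to be the component of $\partial(\alpha\times\theta_\e)$ on the closed stratum.
\end{defn}

Thus $\partial_0$ is the ordinary differential.

\begin{prop}\label{prop:square}
For every $\e$ we have $\sum_{\e'+\e''=\e}\partial_{\e''}\partial_{\e'}=0$.
\end{prop}
\begin{proof}
We first show that in $C(\cL_m\times T)$
\begin{equation}\label{eq:factor}
\partial(\alpha\times\theta_\e)=\sum_{\e'+\e''=\e}(\partial_{\e'}\alpha)\times\theta_{\e''},
\end{equation}
where each term is placed on the stratum $\cL\times\cB^*_{|\e''|}$.

Fix $m'+m''=m$. Multiplication of coprime polynomials is \'etale. It gives an \'etale map $\mu$ from the open part of $\cL_{m'}\times\cB^*_{m''}$ where $Q'$ and $Q''$ are coprime to $\cL_m$. The locus $Q'=t^{m'}$ maps isomorphically onto the stratum $\cL\times\cB^*_{m''}$. Pulling back to configuration spaces shows that
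\[
\mu^*(\alpha\times\theta_\e)=\sum_{\e'+\e''=\e,\ |\e'|=m'}(\alpha\times\theta_{\e'})\times\theta_{\e''}.
\]
The differential commutes with $\mu^*$. It also commutes with $-\times\theta_{\e''}$, because $\theta_{\e''}$ has degree $0$. Applying it and taking the component along $Q'=t^{m'}$ gives \eqref{eq:factor} on this stratum.

Now apply $\partial$ to \eqref{eq:factor} and take the component on the closed stratum. The left side gives zero. The term indexed by $(\e',\e'')$ is supported on the closed subspace $\cL_{|\e''|}\times T$, so it contributes $\partial_{\e''}\partial_{\e'}\alpha$.
\end{proof}

\section{The energy of a collision}\label{s:energy}

\begin{defn}
Let $x$ and $y$ be stable points of $\cL\times T$ and let $|\e|=m$. We call $(y,\e,x)$ a \emph{transition} if $(t^m,x)$ has codimension one in the closure in $\cL_m\times T$ of some point $\xi$ of the cycle $y\times\theta_\e$. Its \emph{energy} with respect to a boundary divisor $B$ on $X$ or $Y$ is
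\[
\epsilon(B)=v_y(B)+\langle\e,B\rangle-v_x(B).
\]
\end{defn}

The component of $\partial_\e$ from $y$ to $x$ vanishes unless $(y,\e,x)$ is a transition, and in that case
\begin{equation}\label{eq:dim}
d(x)=d(y)-\langle\e,K_X\rangle-1 .
\end{equation}
Each discrete valuation ring $R\subset\kappa(\xi)$ contributing to this component gives an $R$-point of $\cL_m\times T$. Enlarge $R$ to a complete discrete valuation ring $R'$ over which $Q=\prod(t-s_i)$. The $s_i$ are distinct nonzero elements of the maximal ideal, so $\hat R'_{tQ}=R'[[t]]$. We obtain a map
\begin{equation}\label{eq:wedge}
\gamma:\Spec R'[[t]][1/tQ]\longrightarrow U .
\end{equation}
Its expansion along $t=0$ is the loop $y$, its expansion along $t=s_i$ is one of the $\eta_a$, and its reduction is the loop $x$.

\begin{lem}\label{lem:energy}
Let $B$ be a boundary divisor on $V$ with a base point free positive multiple. Then $\epsilon(B)\ge0$. If $B$ is ample and $\epsilon(B)=0$, then \eqref{eq:wedge} extends to a morphism $\Spec R'[[t]]\to V$. If it extends, then the energy vanishes for all boundary divisors on $V$.
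\end{lem}
\begin{proof}
We may assume that $\mathcal O(B)$ is generated by sections $g_\nu$, and that it is very ample if it is ample. Let $\eta_{a_i}$ be the loop at $s_i$. By \eqref{eq:poles} and normality, the elements
\[
\tilde g_\nu=t^{v_y(B)}\prod_i(t-s_i)^{v_{a_i}(B)}\,g_\nu(\gamma)
\]
lie in $R'[[t]]$. By \eqref{eq:poles} again, the least order in $t$ of their reductions is $\epsilon(B)$. So $\epsilon(B)\ge0$. In case of equality some $\tilde g_\nu$ is a unit, and for very ample $B$ the $\tilde g_\nu$ define the extension.

If $\gamma$ extends, then for any boundary divisor $B$ the divisor $\gamma^*B$ has equation $t^{v_y(B)}\prod(t-s_i)^{v_{a_i}(B)}$. Reducing this equation gives $\epsilon(B)=0$.
\end{proof}

\begin{lem}\label{lem:finite}
Let $H$ be an ample boundary divisor on $X$. For fixed $y$, only finitely many $\e$ occur in transitions $(y,\e,x)$ for which $\epsilon(H)$ is below a given bound.
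\end{lem}
\begin{proof}
For $c\gg0$ the divisors $cH\pm K_X$ and $cH\pm D_X$ are ample. By Lemma \ref{lem:energy}, $\epsilon(K_X)$ and $\epsilon(D_X)$ are therefore bounded. Lemma \ref{lem:stable} and \eqref{eq:dim} give
\[
d_X(x)=d_X(y)-1-\epsilon(K_X).
\]
So $v_x(D_X)$ is bounded by Lemma \ref{lem:contact}. Hence $|\e|=\epsilon(D_X)+v_x(D_X)-v_y(D_X)$ is bounded as well.
\end{proof}

We call a transition \emph{$V$-regular} if $\e$ involves only divisors that appear on $V$, and the energy vanishes for all boundary divisors on $V$.

\begin{prop}\label{prop:compare}
The sum of the components of the operators $\partial_\e$ along $V$-regular transitions is the differential of $C(JV\times T)$.
\end{prop}
\begin{proof}
Fix stable points $x$ and $y$, and put $D=D_V$, $j=v_y(D)$ and $m=v_x(D)-j$. Suppose that $(y,\e,x)$ is a $V$-regular transition. Then $|\e|=m$, and by Lemma \ref{lem:energy} the point $x$ specialises $y$ in $JV\times T$. Moreover $\langle\e,K_V\rangle=\langle\e,K_X\rangle$, so \eqref{eq:dim} gives $d_V(x)=d_V(y)-1$. We may therefore assume that $x$ has codimension one in the closure $\bar y\subset JV\times T$, since otherwise both components vanish. Let $O=\mathcal O_{\bar y,x}$.

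Let $\cZ$ parametrise pairs $(Q,\gamma)$, where $Q$ is monic of degree $m$ and
\[
\gamma:\Spec\hat R_{tQ}\to V,\qquad \gamma^*D=\dv(t^jQ).
\]
The condition on $\gamma^*D$ depends only on $\gamma$ modulo $(tQ)^{j+2}$. Since $V$ is smooth, it follows that $\cZ$ is placid. There is a monomorphism $\cZ\to\cL_m$, and restriction to the origin gives a map $\cZ\to JV$.

Let $\cZ_y\subset\cZ\times T$ be the scheme-theoretic preimage of $\bar y$, and let $O'$ be its local ring at the stable point $x'=(t^m,x)$. Consider a point of $\bar y$ centred at $x$, with values in an Artin local ring $R$. By Weierstrass preparation, $\gamma^*D=\dv(t^jQ)$ for a unique monic $Q$ reducing to $t^m$, and then $\hat R_{tQ}=R[[t]]$. So the point lifts uniquely to a point of $\cZ_y$ centred at $x'$. Hence $O\to O'$ is a map of noetherian local rings that is an isomorphism on completions. In particular it is flat.

Let $\tilde O$ be the normalisation of $O$. The ring $\tilde O\otimes_OO'$ has the same completion as $\tilde O$, so it is the normalisation of $O'$. The discrete valuation rings of the two normalisations thus correspond bijectively, with the same uniformisers and residue fields. So the component of the differential of $C(JV\times T)$ from $y$ to $x$ can be computed in $O'$.

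By flatness, the minimal primes of $O'$ are the maximal points of the fibre of $\cZ_y$ over $y$ that specialise to $x'$. This fibre is $y\times\cZ^*$. Here $\cZ^*$ parametrises polynomials $Q$ with $Q(0)\ne0$ together with maps $\gamma:\Spec\hat R_Q\to V$ such that $\gamma^*D=\dv Q$. We claim that the maximal points of $\cZ^*$ are exactly the points of the cycles $\theta_\e$ with $|\e|=m$ that involve only divisors on $V$.

Indeed, work in the smooth space of pairs $(Q,\gamma\bmod Q^2)$. There $\cZ^*$ is open in the zero locus of a section of a bundle of rank $m$, so its components have codimension at most $m$. The polynomials with exactly $\rho$ distinct roots have codimension $m-\rho$. For fixed $Q$, the jets of $\gamma$ at the different roots are independent. A simple root imposes one condition, and a multiple root imposes at least two because $D$ is generically smooth. So the locus $\rho<m$ has codimension at least $(m-\rho)+(\rho+1)>m$. Thus $Q$ is squarefree at the maximal points. Over $\mathrm{Conf}_m$, the space $\cZ^*$ is a product of copies of the space of arcs with contact one, whose maximal points are the $\eta_a$. This proves the claim.

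It remains to match the valuations. A valuation contributing to a $V$-regular transition from $y$ to $x$ gives, by Lemma \ref{lem:energy}, an $R'$-point of $\cZ_y$ centred at $x'$. So it dominates $O'$ and belongs to its normalisation. Conversely, take a valuation of the normalisation of $O'$, lying over a point $\xi$ of $y\times\theta_\e$. It gives a family \eqref{eq:wedge} that extends to $V$, so all energies on $V$ vanish. From $d_V(x)=d_V(y)-1$ we get $d(x)=d(\xi)-1$. Hence it contributes to a $V$-regular transition. The two components are therefore the same sum of residues.
\end{proof}

\section{Two completions}\label{s:complete}

We now fix the following data, all consisting of boundary divisors.
\begin{itemize}
\item[(a)] An ample divisor $H$ on $X$ and an integer $b\ge1$. We put $G=H+bK_X$ and $G'=f_*G$. We assume that $G'$ is ample, and that $v_a(G)>v_a(G')$ for every exceptional $D_a$.
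\item[(b)] A divisor $A$, pulled back to both $X$ and $Y$ from a very ample divisor on a variety over which $f$ is defined. We allow $A=0$.
\end{itemize}
The number $v_x(A)$ is the same on $X$ and on $Y$. By (a), a section of a multiple of $G'$ is a section of the same multiple of $G$. So \eqref{eq:poles} gives
\begin{equation}\label{eq:GG}
v_x(G)\ge v_x(G')\qquad\text{for every loop }x.
\end{equation}

\begin{defn}
A \emph{monomial} is an expression $\alpha q^i$, where $i\in\mathbb Z$ and $\alpha\in K^M_r(\kappa(x))$ for a stable point $x$ of $\cL\times T$. Its two \emph{weights} are
\[
w_X=i-v_x(H),\qquad w_Y=i-v_x(G')+b\,(r-d(x)).
\]
Let $\hat C_V(T)$ be the completion of $C(\cL\times T)[q^{\pm1}]$ with respect to $w_V$. In each degree $r$, it consists of the formal sums with finitely many monomials of weight below any given bound. Let $F^s\hat C_V(T)$ be the part with $w_V\ge s$. We put
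\[
\mathfrak d=\sum_\e q^{\langle\e,H\rangle}\,\partial^A_\e,
\]
where $\partial_\e^A$ consists of the components of $\partial_\e$ along transitions with $\epsilon(A)=0$.
\end{defn}

\begin{prop}\label{prop:complex}
The operator $\mathfrak d$ makes $\hat C_V(T)$ a filtered complex. Forgetting the power of $q$ gives isomorphisms of complexes
\[
\gr^s\hat C_V(T)\cong C(JV\times T).
\]
Moreover $F^s\hat C_X(T)\subset F^{s-b\dim T}\hat C_Y(T)$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:stable} and \eqref{eq:GG},
\[
w_Y-w_X=v_x(G)-v_x(G')+b\,(r-d_X(x))\ \ge\ -b\dim T ,
\]
which gives the inclusion. A transition changes $w_X$ by $\epsilon(H)$. By \eqref{eq:dim}, it changes $w_Y$ by
\[
\epsilon(G')+\sum_a e_a\bigl(v_a(G)-v_a(G')\bigr).
\]
By Lemma \ref{lem:energy} and (a), the change in $w_V$ is non-negative, and it is zero exactly for the $V$-regular transitions.

By Lemma \ref{lem:finite}, the series obtained by applying $\mathfrak d$ to a monomial converges in $\hat C_X(T)$, and hence also in $\hat C_Y(T)$. So $\mathfrak d$ extends continuously to both completions. The energy $\epsilon(A)$ is non-negative, and it is additive under composition of transitions. Hence Proposition \ref{prop:square} also holds for the $\partial_\e^A$, and $\mathfrak d^2=0$.

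For given $x$ and $r$, exactly one power of $q$ has weight $s$. The $V$-regular transitions have $\epsilon(A)=0$. The description of $\gr^s$ now follows from Proposition \ref{prop:compare}.
\end{proof}

\begin{lem}\label{lem:corr}
Let $S$ and $T$ be smooth projective varieties. A class $\alpha\in A_p(S\times T,r')$ defines maps
\[
\alpha\circ-:H_r\bigl(F^s\hat C_V(S)\bigr)\longrightarrow H_{r+r'}\bigl(F^{s+\lambda}\hat C_V(T)\bigr),
\]
where $\lambda=0$ for $V=X$ and $\lambda=b(r'+\dim S-p)$ for $V=Y$. These maps are additive in $\alpha$. They are compatible with changing $s$, with multiplication by $q$ and with the inclusion $\hat C_X\subset\hat C_Y$. On graded pieces they induce the usual composition of correspondences. For classes of degree $0$ we have $\alpha'\circ(\alpha\circ\xi)=(\alpha'\circ\alpha)\circ\xi$.
\end{lem}
\begin{proof}
Consider proper pushforward, smooth pullback and multiplication by a unit, all in the variable $T$. These operations commute, up to the usual signs, with the differential of $\cL_m\times T$, with $-\times\theta_\e$, and with taking the component on a stratum. They do not change the numbers $v_x(B)$. So they commute with $\mathfrak d$ up to sign, and they shift weights by constants.

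The same holds for the cross product with a cycle of $C(T')$, for another scheme $T'$. By the Leibniz rule, the induced map on homology depends only on the class of that cycle. A closed subscheme of $T$ and its complement give a short exact sequence of filtered complexes, and hence a connecting homomorphism. Finally, pullback to a vector bundle over $T$ is a quasi-isomorphism on graded pieces by Proposition \ref{prop:complex}. By completeness it is a quasi-isomorphism on each $F^s$.

We can therefore define Gysin maps on homology by Rost's formula \cite[\S\S11--12]{Rost}. The deformation to the normal bundle $N$ of the diagonal of $S$ is the union of $N$ and $S\times S\times\mathbb G_m$. Let $\tau$ be the coordinate on $\mathbb G_m$, let $\delta$ be the connecting homomorphism, and let $\nu:N\to S$ be the projection. After taking the product with any other scheme, we put
\[
\Delta_S^!=(\nu^*)^{-1}\circ\delta\circ\{\tau\}\circ \mathrm{pr}^*,
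\qquad
\alpha\circ\xi=\mathrm{pr}_{T*}\,\Delta_S^!(\xi\times\alpha).
\]
The value of $\lambda$ and the stated compatibilities follow from this formula.

Each constituent of $\Delta_S^!$ commutes, up to sign, with cross products and pushforwards in the other factors. The maps $\Delta_S^!$ and $\Delta_{S'}^!$ in different factors also commute. Indeed, $\delta$ and $\{\tau\}$ each anticommute with $\delta'$ and with $\{\tau'\}$, and all of them commute with smooth pullbacks. For the pair $\delta,\delta'$ this is the anticommutation of the connecting maps in a $3\times3$ diagram of complexes. Thus, for $\alpha\in\CH(S\times S')$ and $\alpha'\in\CH(S'\times T)$, both sides of the last formula of the lemma are the pushforward of $\Delta_S^!\Delta_{S'}^!(\xi\times\alpha\times\alpha')$.
\end{proof}

Let $\cH_V(T)=H_0(\hat C_V(T))$, and let $F^s\cH_V(T)$ be the image of $H_0(F^s\hat C_V(T))$. Let $\Xi_V\in C_0(\cL\times V)$ be the generic point of
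\[
\{(\gamma,\gamma(0))\}\subset JV\times V .
\]
It has $d=0$, and all the numbers $v_x(B)$ vanish on it, so both of its weights are $0$. Since the complexes vanish in degree $-1$, it defines a class in $\cH_X(V)$ and in $\cH_Y(V)$.

For $\alpha\in\CH_p(V\times T)$, we give $\alpha q^i$ the weight $i$ if $V=X$, and the weight $i+b(n-p)$ if $V=Y$.

\begin{prop}\label{prop:structure}
Let $T$ be a smooth projective variety. The map
\[
\sigma:\CH(V\times T)[q^{\pm1}]\longrightarrow\cH_V(T),\qquad \Theta\longmapsto\Theta\circ\Xi_V,
\]
has the following properties.
\begin{itemize}
\item[(i)] For $s'\ge s$, every element of $F^s\cH_V(T)$ is congruent modulo $F^{s'}$ to some $\sigma(\Theta)$, where all terms of $\Theta$ have weight at least $s$.
\item[(ii)] If $\sigma(\Theta)\in F^s\cH_V(T)$, then all nonzero terms of $\Theta$ have weight at least $s$.
\end{itemize}
\end{prop}
\begin{proof}
By Proposition \ref{prop:complex} we have $H_r(\gr^s\hat C_V(T))=\bigoplus_pA_p(V\times T,r)$. In $\gr^0\hat C_V(V)$, the cycle $\Xi_V$ is the pullback of the diagonal. Given $\alpha\in A_p(V\times T,r)$, choose $i$ such that $q^i\alpha\circ\Xi_V$ is defined in $H_r(F^s\hat C_V(T))$. Its image in $H_r(\gr^s)$ is $\alpha\circ\Delta_V=\alpha$. So $H_r(F^s)\to H_r(\gr^s)$ is surjective for every $r$ and $s$.

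For $r=1$, this shows that the sequences
\[
0\to H_0(F^{s+1})\to H_0(F^s)\to\CH(V\times T)\to0
\]
are exact. Since $\hat C_V(T)$ is the union of the $F^s$, we get $\gr^s\cH_V(T)=\CH(V\times T)$, and $\sigma$ is an isomorphism on graded pieces. Statement (i) follows by successive approximation. Statement (ii) follows by considering the terms of least weight.
\end{proof}

\section{Main result}\label{s:main}

We first record a standard fact, valid in every characteristic.

\begin{lem}\label{lem:contraction}
Let $f:X\dashrightarrow Y$ be a birational map of smooth projective varieties. Every $f$-exceptional prime divisor occurs with positive coefficient in $K_X-f^*K_Y$. If $f$ is defined over a projective variety $Z$ and $K_Y$ is ample over $Z$, then $f$ is a birational contraction.
\end{lem}
\begin{proof}
The map $f$ is defined in codimension one, and its Jacobian vanishes along the divisors that it contracts. This gives the first claim.

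For the second, choose $A$ pulled back from $Z$ such that $K_Y+A$ is ample. Pullback of pluricanonical forms along $f$ and $f^{-1}$ identifies the sections of $\nu(K_X+A)$ with those of $\nu(K_Y+A)$. By the first claim applied to $f^{-1}$, all these sections vanish along any divisor of $Y$ that $f^{-1}$ contracts. For $\nu\gg0$ they have no common zero on $Y$, so there is no such divisor.
\end{proof}

Both theorems follow from the next proposition.

\begin{prop}\label{prop:main}
Given the data of Section \ref{s:complete}, there are $\Phi\in\CH(X\times Y)[q]$ and $\Psi\in\CH(Y\times X)[q^{\pm1}]$ such that
\[
\Phi\circ\Psi\equiv\Delta_Y\pmod{q^{n+1}}.
\]
\end{prop}
\begin{proof}
Put $s=(2b+1)n+1$. By Proposition \ref{prop:structure}(i), we can choose $\Phi$ and $\Psi$, with all terms of non-negative weight, such that
\begin{equation}\label{eq:approx}
\Xi_Y-\Phi\circ\Xi_X\in F^s\cH_X(Y),\qquad \Xi_X-\Psi\circ\Xi_Y\in F^s\cH_Y(X).
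\end{equation}
In particular, $\Phi$ involves only non-negative powers of $q$.

By Proposition \ref{prop:complex}, the first element maps into $F^{s-bn}\cH_Y(Y)$. By Lemma \ref{lem:corr}, composition with $\Phi$ sends the second element into $F^{s-bn}\cH_Y(Y)$ as well. Adding the two and using associativity, we find
\[
(\Delta_Y-\Phi\circ\Psi)\circ\Xi_Y\in F^{s-bn}\cH_Y(Y).
\]
Let $\alpha q^i$ be a nonzero term of $\Delta_Y-\Phi\circ\Psi$, with $\alpha$ of dimension $p$. Proposition \ref{prop:structure}(ii) gives $i+b(n-p)\ge s-bn$. Hence $i\ge s-2bn=n+1$.
\end{proof}

The theorems are trivial for $n=0$, so we assume $n\geq 1$.

\begin{proof}[Proof of Theorem \ref{thm:scaling}]
Replace $H$ by $(1-\varepsilon)H$ for a small rational $\varepsilon>0$. This replaces $G$ by $(1-\varepsilon)G+\varepsilon K_X$. The divisor $f_*G$ remains ample. By Lemma \ref{lem:contraction}, every exceptional divisor now has positive coefficient in $G-f^*f_*G$.

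Clear denominators and choose $U$ disjoint from the support of $H$. This gives the data of Section \ref{s:complete} with $A=0$. For $\Phi$ and $\Psi$ as in Proposition \ref{prop:main}, the element $\Phi\circ\Psi$ is invertible in the ring of correspondences $\CH(Y\times Y)[[q]]$. We replace $\Psi$ by $\Psi\circ(\Phi\circ\Psi)^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flip}]
By Lemma \ref{lem:contraction}, $f$ is a birational contraction. Let $A$ be the pullback of a very ample divisor on $Z$ that does not contain the image of $X$. We choose it so positive that $A-K_X$ and $A+K_Y$ are ample, and we take $U$ disjoint from $A$. Put $H=A-K_X$ and $b=2$. Then $G=A+K_X$ and $G'=A+K_Y$, so condition (a) of Section \ref{s:complete} holds by Lemma \ref{lem:contraction}.

The complexes now have an additional grading. Give a monomial the degree
\[
g=i-v_x(A)+r-d(x).
\]
By \eqref{eq:dim}, a transition occurring in $\mathfrak d$ changes $g$ by $\epsilon(A)=0$. So projection to degree zero is a map of filtered complexes. The cycles $\Xi_V$ have degree zero. All the operations in Lemma \ref{lem:corr} are homogeneous, and for $\alpha$ of dimension $p$ the class $q^i\alpha\circ\Xi_V$ has degree $i+n-p$.

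We may therefore discard from $\Phi$ and $\Psi$ in \eqref{eq:approx} all terms with $p\ne n+i$. The remaining terms have weight $i$ in $\Phi$ and weight $-i$ in $\Psi$, and these weights are non-negative. Thus
\[
\Phi=\sum_{i=0}^n\Phi_iq^i,\qquad \Psi=\sum_{i=0}^n\Psi_iq^{-i},
\]
with $\Phi_i\in\CH^{n-i}(X\times Y)$ and $\Psi_i\in\CH^{n+i}(Y\times X)$. The classes $\Phi_0$ and $\Psi_0$ are the images of $\Xi_Y$ in $\gr^0\cH_X(Y)$ and of $\Xi_X$ in $\gr^0\cH_Y(X)$. These are the closures of the graphs of $f$ and $f^{-1}$.

The proof of Proposition \ref{prop:main} shows that $\Delta_Y-\Phi\circ\Psi$ involves only powers $q^i$ with $i>n$. But no such powers occur in $\Phi\circ\Psi$. Hence $\Phi\circ\Psi=\Delta_Y$, and we set $q=1$.
\end{proof}

\section{Applications}\label{s:app}

\subsection{Motives and Chow groups}
We use contravariant Chow motives with integral coefficients.

\begin{cor}\label{cor:motive}
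In the situation of Theorem \ref{thm:scaling}, $h(Y)$ is a direct summand of a finite direct sum of Tate twists of $h(X)$. In the situation of Theorem \ref{thm:flip}, it is a direct summand of $\bigoplus_{i=0}^nh(X)(i)$, and for every $c$ there is a split injection
\[
\bigoplus_{i\ge c}\CH^i(Y)\longrightarrow\bigoplus_{i\ge c}\CH^i(X).
\]
\end{cor}
\begin{proof}
In Theorem \ref{thm:scaling}, take the coefficient of $q^0$ in $\Phi\circ\Psi=\Delta_Y$, and then its component of codimension $n$. This writes the identity of $h(Y)$ as a finite sum of morphisms that factor through Tate twists of $h(X)$. In Theorem \ref{thm:flip}, the component of codimension $n$ reads $\sum\Phi_i\circ\Psi_i=\Delta_Y$. The injection is $\sum\Psi_i$, which does not lower codimension.
\end{proof}

So any property of motives that is stable under sums, summands and Tate twists passes from $X$ to $Y$. This includes being a sum of Tate motives, and being finite-dimensional in the sense of Kimura. Over $\mathbb C$ it includes torsion-freeness of integral cohomology, and the validity in all degrees of the Hodge conjecture or of the integral Hodge conjecture.

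\subsection{Hodge numbers}
Write $h^{i,j}(V)=\dim_kH^j(V,\Omega_V^i)$. Over any perfect field, integral correspondences between smooth projective varieties act on Hodge cohomology, compatibly with composition \cite{CR}. A class of codimension $n+l$ shifts the bidegree by $(l,l)$.

\begin{cor}
In the situation of Theorem \ref{thm:scaling}, for every integer $l$,
\[
\sum_{i-j=l}h^{i,j}(Y)\le\sum_{i-j=l}h^{i,j}(X).
\]
In the situation of Theorem \ref{thm:flip}, for all integers $i$ and $j$,
\[
\sum_{l\ge0}h^{i+l,j+l}(Y)\le\sum_{l\ge0}h^{i+l,j+l}(X).
\]
\end{cor}
\begin{proof}
In the first case, $\Psi$ induces an injective $k((q))$-linear map on Hodge cohomology that preserves $i-j$. In the second case, $\sum\Psi_l$ induces an injective $k$-linear map that preserves $i-j$ and does not lower $i$.
\end{proof}

For comparison, in positive characteristic the equality of Hodge numbers for $K$-equivalent varieties is proved in \cite{ASS} assuming a form of resolution of singularities. The inequalities above are unconditional.

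\subsection{Canonical models}

\begin{cor}
Let $X$ and $Y$ be smooth projective varieties that are birational over a projective variety $Z$, and suppose that $K_Y$ is ample over $Z$. Then the conclusion of Theorem \ref{thm:scaling} holds.
\end{cor}
\begin{proof}
By Lemma \ref{lem:contraction}, the birational map $f$ is a contraction. Choose a nef divisor $A$ pulled back from $Z$ such that $K_Y+A$ is ample, and let $H_0$ be ample on $X$. For small rational $\varepsilon>0$, put $G=K_X+A+\varepsilon H_0$. Then $f_*G$ is ample, and $G-f^*f_*G$ is effective by Lemma \ref{lem:contraction}.
\end{proof}

Taking $Z=\Spec k$, we see that a smooth projective variety with ample canonical bundle satisfies the first statements of the two previous corollaries with respect to each of its smooth projective birational models.

\end{document}
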